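\documentclass[11pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}

\newcommand{\R}{\mathbb R}
\newcommand{\G}{\mathbb G}
\renewcommand{\L}{\mathcal L}
\newcommand{\I}{\mathcal I}
\newcommand{\Rot}{\mathcal O}
\newcommand{\Max}{\mathcal M}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\av}{\operatorname{av}}
\newcommand{\nh}{\nabla_{\rm H}}
\newcommand{\dH}{d_{\rm H}}
\newcommand{\W}{W_{\rm H}}
\newcommand{\Wl}{W_{\rm H,loc}}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\left\Vert#1\right\Vert}

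\begin{document}

\title{Geometric rigidity of subRiemannian isometries}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Geometric rigidity, Piola identity, quasiregular maps, subRiemannian geometry}

\begin{abstract}
We prove the Friesecke--James--M\"uller rigidity estimate on compact equiregular subRiemannian manifolds and on John domains of Carnot groups, in every step and for every exponent $1<p<\infty$. The proof rests on a Piola identity for maps that are Lipschitz only on a subset of their domain. The same identity yields Reshetnyak's theorem in this setting: nonconstant quasiregular maps between equiregular subRiemannian manifolds are open and discrete.
\end{abstract}

\maketitle

\section{Introduction}

A map on a Euclidean domain whose gradient is everywhere a rotation is a rigid motion. In 1961 John \cite{John} showed that this fact is stable when the gradient is uniformly close to the rotations. Reshetnyak later obtained a qualitative version under an integral hypothesis. The sharp form is due to Friesecke, James and M\"uller \cite{FJM}: on a bounded Lipschitz domain, for every Sobolev map $f$ there is a single rotation $R$ with
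\[
\norm{\nabla f-R}_{L^p}\le C\norm{\dist(\nabla f,SO(n))}_{L^p}.
\]
They treat $p=2$; see \cite{CS} for $1<p<\infty$. On Riemannian manifolds such an inequality is a quantitative form of the Myers--Steenrod theorem. The qualitative statement was proved by Kupferman, Maor and Shachar \cite{KMS}, and the sharp one, for self-maps of a compact manifold, by Conti, Dolzmann and M\"uller \cite{CDM}.

In subRiemannian geometry the exact case is understood. Isometries between open subsets of Carnot groups are affine \cite{LO}. Capogna and Le Donne \cite{CL} proved that isometries of equiregular manifolds are smooth and form a Lie group, and equiregularity has recently been removed in \cite{Iso}. Much less is known about stability. Arcozzi and Morbidelli \cite{AM} and Isangulova and Vodopyanov \cite{IV} proved versions of John's theorem in Heisenberg groups, for maps with uniformly small distortion. To our knowledge, no estimate with an integral norm on the right-hand side was available in any non-Riemannian example. The Euclidean proof begins by replacing $f$ with a Lipschitz map that agrees with it off a small set. That step depends on Lipschitz extension, which fails already for maps between Heisenberg groups \cite{BLP}.

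In this paper $M$ and $N$ are connected, oriented, equiregular subRiemannian manifolds without boundary, with the same growth vector. They have dimension $n\ge2$, step $s$ and Hausdorff dimension $Q$. On both we write $\Delta$ for the horizontal bundle, $d$ for the Carnot--Carath\'eodory distance and $\vol$ for the Popp volume form. At almost every point, a Sobolev map $f:M\to N$ has a horizontal differential $\dH f(x):\Delta_x\to\Delta_{f(x)}$, which extends to a homomorphism $Df(x)$ of the tangent Carnot groups. Let $J_f(x)$ be the determinant of $Df(x)$; see Section~\ref{prelim} for these notions. We measure the failure of $f$ to be an isometry by the {\it strain}
\begin{equation}\label{strain}
e_f(x):=\dist\big(\dH f(x),\,O(\Delta_x,\Delta_{f(x)})\big)+\one_{\{J_f\le0\}}(x),
\end{equation}
where $O(\cdot,\cdot)$ is the set of linear isometries and the distance is taken in operator norm. In $\R^n$ the strain is comparable to $\dist(\nabla f,SO(n))$.

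Let $\I(M,N)$ be the set of smooth orientation-preserving local isometries from $M$ to $N$. If $M$ is compact, comparing volumes shows that $\I(M,M)$ is the group of orientation-preserving isometries. Our main results are the next two theorems. Neither assumes that $f$ is injective or continuous.

\begin{theorem}\label{main}
Let $M$ and $N$ be compact, let $1<p<\infty$, and fix a smooth embedding $\iota:N\to\R^m$. There is a constant $C>0$ with the following property. If $\I(M,N)\neq\emptyset$, then for every $f\in\W^{1,p}(M,N)$ there is $\phi\in\I(M,N)$ such that
\[
\norm{\iota\circ f-\iota\circ\phi}_{\W^{1,p}(M)}\le C\norm{e_f}_{L^p(M)}.
\]
If $\I(M,N)=\emptyset$, then $\norm{e_f}_{L^p(M)}\ge 1/C$ for every such $f$.
\end{theorem}

\begin{theorem}\label{carnot}
Let $\G$ be a Carnot group, let $\Omega\subset\G$ be a John domain, for instance a ball, and let $1<p<\infty$. For every $f\in\W^{1,p}(\Omega,\G)$ there is an orientation-preserving isometric automorphism $R$ of $\G$ such that
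\[
\norm{\dH f-\dH R}_{L^p(\Omega)}\le C\norm{e_f}_{L^p(\Omega)}.
\]
The constant depends only on $\G$, $p$ and the John constant of $\Omega$.
\end{theorem}

Dilations show that the linear rate cannot be improved. The orientation term in \eqref{strain} is needed to exclude folding maps, such as those of $\G\times\R$.

The proofs go through two statements that may be useful elsewhere. The first one replaces Lipschitz truncation. For a horizontal vector field $Y$ on $N$, define a horizontal field $f^\#Y$ on $M$ by
\begin{equation}\label{sharp}
i_{f^\#Y(x)}\vol=Df(x)^*\big(i_{Y(f(x))}\vol\big).
\end{equation}
Where $J_f\ne0$ this reads $f^\#Y=J_f\,(\dH f)^{-1}(Y\circ f)$.

\begin{theorem}\label{piola}
Let $\Omega'\Subset\Omega\Subset M$ be open and let $K\subset N$ be compact. There are $c,C>0$ with the following property. Let $f\in\W^{1,p}(\Omega,N)$, $p>1$, be $\lambda$-Lipschitz on a relatively closed set $E\subset\Omega$, where
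\[
\lambda\ge1,\qquad f(E)\subset K,\qquad \lambda^Q\vol(\Omega\setminus E)\le c.
\]
Then for every smooth, compactly supported horizontal field $Y$ on $N$ and every $\psi\in C_c^\infty(\Omega')$,
\begin{multline*}
\Big|\int_E\langle f^\#Y,\nh\psi\rangle+\psi\,J_f\,(\dv Y)\circ f\Big|\\
\le C\int_{\Omega\setminus E}\lambda^{Q-1}\norm{Y}_\infty|\nh\psi|+\lambda^Q\norm{\dv Y}_\infty|\psi|.
\end{multline*}
\end{theorem}

When $M$ is compact we allow $\Omega'=\Omega=M$. For $E=\Omega$ the conclusion is the Piola identity. In that form it is due to Dairbekov \cite{Dair} in Heisenberg groups and to Vodopyanov \cite{Vod2} in step two. In general Carnot groups it is a case of the pullback theorem of Kleiner, M\"uller and Xie \cite{KMX1,KMX2}, who also discuss equiregular manifolds. These results concern maps with sufficiently high integrability on a whole open set. Theorem~\ref{piola} asks for no quantitative control of $f$ outside $E$.

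Like \cite{KMX1}, we approximate $f$ by maps that respect the anisotropic scaling without being contact. The new point is to do this at the variable scale $\dist(\cdot,E)$, and to average the test function at the same scale. The resulting Whitney-type extension is not Lipschitz for the Carnot--Carath\'eodory distances, but it is good enough for Stokes' theorem.

The argument of \cite{CL} rests on the fact that isometries intertwine the subLaplacians $\L=\dv\nh$. Our second statement is a stable version of this fact.

\begin{theorem}\label{laplace}
In the situation of Theorem~\ref{piola}, assume that $e_f\le1$ a.e.\ on $E$, and let $u\in C^\infty_c(N)$. Then
\[
\L(u\circ f)=(\L u)\circ f+\dv h+h_0\qquad\text{in }\Omega',
\]
for a horizontal field $h$ and a function $h_0$ satisfying
\[
\norm{h}_{L^p}+\norm{h_0}_{L^p}\le C\big(\norm{e_f}_{L^p(\Omega)}+\vol(\Omega\setminus E)^{1/p}\big).
\]
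Here $C$ may also depend on $\lambda$ and $u$.
\end{theorem}

Theorems~\ref{main} and~\ref{carnot} then follow by compactness and linearization, a scheme also used in \cite{CDM}. The equation in Theorem~\ref{laplace} has no term quadratic in the gradient, and for this reason we need neither a Bochner formula nor a Korn inequality.

We end with two applications. The first extends \cite{John,AM,IV}.

\begin{corollary}\label{john}
Let $0<\eps\le1$, and let $f$ be an orientation-preserving $(1+\eps)$-biLipschitz embedding.
\begin{enumerate}
\item[(i)] If $f:M\to M$ with $M$ compact, there is an isometry $\phi$ of $M$ with $\sup|\iota\circ f-\iota\circ\phi|\le C\eps$ and $\sup d(f,\phi)\le C\eps^{1/s}$.
\item[(ii)] If $f:B\to\G$, where $B$ is a ball of radius $r$ in a Carnot group $\G$, there is an isometry $\phi$ of $\G$ with $\sup_Bd(f,\phi)\le C\eps^{1/s}r$. The exponent $1/s$ is optimal in every Carnot group.
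\end{enumerate}
\end{corollary}

The second concerns quasiregular maps. Reshetnyak's theorem \cite{Resh} says that in $\R^n$ they are constant or else open and discrete. Manfredi and Villamor \cite{MV} extended it to unbounded distortion. Its validity in Carnot groups has been studied since the work of Heinonen and Holopainen \cite{HH}. It is known in Heisenberg-type groups, and more generally when there is a sufficiently regular singular solution of the $Q$-Laplace equation; see \cite{Dair,Vod2,BV}. The partial extension of Reshetnyak's theory in \cite{KMX2} likewise involves locally Lipschitz $Q$-harmonic functions. On manifolds, openness and discreteness are usually made part of the definition, as in \cite{FLP}.

\begin{theorem}\label{resh}
Let $f\in\Wl^{1,Q}(M,N)$ be continuous and nonconstant. Assume that
\[
|\dH f|^Q\le K_f\,J_f\qquad\text{a.e.},
\]
where $K_f\ge1$ is a constant, or more generally a function in $L^\gamma_{\rm loc}(M)$ for some $\gamma>Q-1$. Then $f$ is open and discrete.
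\end{theorem}

Following the Euclidean argument of Onninen and Zhong \cite{OZ}, we avoid $Q$-harmonic functions altogether. Our test fields come from the linear subLaplacian.

Equiregularity is used in an essential way, through the estimate $\vol B(x,r)\asymp r^Q$. We do not address manifolds with singular points.

\section{Basic definitions and preliminary results}\label{prelim}

Set $\Delta^0=0$, $\Delta^1=\Delta$ and $\Delta^{j+1}=\Delta^j+[\Delta,\Delta^j]$. Equiregularity means that these are subbundles, with $\Delta^s=TM$. Their ranks form the growth vector, and $Q=\sum_jj\operatorname{rank}(\Delta^j/\Delta^{j-1})$. Integrals, averages $\av_B$ and divergences are taken with respect to $\vol$. For a Lipschitz map between smooth manifolds with no mention of $d$, the Lipschitz condition is meant in charts.

\subsection{Tangent cones and measures}

The tangent cone at $x$ is the Carnot group $\G_x$ with Lie algebra $\bigoplus_j\Delta_x^j/\Delta_x^{j-1}$. Iterated brackets map $\Delta_x^{\otimes j}$ onto the $j$-th layer, and we give this layer the quotient inner product. The top exterior powers of this Lie algebra and of $T_xM$ are canonically isomorphic. Together with the orientation, this defines the Popp volume form on $M$ and on $\G_x$; see \cite{Mont}.

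Fix a Riemannian metric extending the subRiemannian one, and let $V_j$ be the orthogonal complement of $\Delta^{j-1}$ in $\Delta^j$. For $r>0$ and $v=\sum_j v_j$ with $v_j\in V_j$, put
\[
|v|_r^2:=\sum_jr^{-2j}|v_j|^2 .
\]
We use the same symbol for the induced norms on forms. On compact sets, for horizontal $Y$,
\begin{equation}\label{volr}
|\vol|_r\asymp r^Q,\qquad |i_Y\vol|_r\le Cr^{Q-1}|Y|.
\end{equation}

Cover a compact set by finitely many local orthonormal frames $X_1,\dots,X_n$ with $X_i\in V_{w_i}$, and define
\[
\Phi_{x,r}(a):=\exp\Big(\sum_ir^{w_i}a_iX_i\Big)(x),\qquad a\in\R^n .
\]
We use two standard facts; see \cite{NSW,Bel,Mont}.
\begin{enumerate}
\item[(S1)] For every $R$ there is $C_R$ such that, for $x$ in the compact set and $r$ small in terms of $R$, the map $\Phi_{x,r}$ is an embedding of $\{|a|\le C_R\}$, and
\[
B(x,Rr)\subset\Phi_{x,r}(\{|a|\le C_R\}),\qquad \Phi_{x,r}(\{|a|\le R\})\subset B(x,C_Rr).
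\]
On $\{|a|\le R\}$ the pullback of $|\cdot|_r$ is $C_R$-equivalent to the Euclidean norm.
\item[(S2)] Fix $x$ and identify $\R^n$ with $\G_x$ by exponential coordinates. As $r\to0$, the pullbacks of $r^{w_i}X_i$ converge in $C^\infty_{\rm loc}$ to the corresponding left-invariant fields. The pullbacks of $d/r$ converge locally uniformly to the distance of $\G_x$.
\end{enumerate}
In particular $\vol B(x,r)\asymp r^Q$ locally uniformly, and the limit
\[
\theta(x):=\lim_{r\to0}r^{-Q}\vol B(x,r)
\]
exists. By (S1), points at distance at least $r/20$ are at distance at least $c>0$ in the Riemannian metric $|\cdot|_r$. So there are Lipschitz functions $\chi$ with
\begin{equation}\label{cutoff}
\one_{B(x,r/20)}\le\chi\le1,\qquad\supp\chi\subset B(x,r/10),\qquad|d\chi|_r\le C.
\end{equation}
Finally, small balls support the $L^p$ Poincar\'e inequality for all $p\ge1$ \cite{Jer}. So do all balls in a Carnot group or in a compact manifold. For the resulting Rellich and Morrey embeddings, see \cite{HaK}.

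\subsection{Sobolev maps}

We denote by $\W^{1,p}(\Omega,N)$ the space of maps having a $p$-weak upper gradient in $L^p(\Omega)$; see \cite{HKST}. In all applications $N$ is compact, or $N$ is a Carnot group, or $f$ is continuous. Such a map is absolutely continuous on almost every horizontal curve. It has a horizontal differential $\dH f$, whose operator norm is a weak upper gradient, and
\[
\nh(u\circ f)=(\dH f)^T(\nh u)\circ f\qquad\text{for }u\in C^\infty_c(N).
\]

There are $\Lambda_0$ and $C$ such that, if $B$ is a small ball with $\Lambda_0B\subset\Omega$, then
\begin{equation}\label{hajlasz}
d(f(x),f(z))\le C\,d(x,z)\big(\Max|\dH f|(x)+\Max|\dH f|(z)\big)
\end{equation}
for $x,z\in B$ outside a null set, which is empty when $f$ is continuous \cite{HaK,HKST}. Here $\Max$ is the uncentered maximal operator over open balls in $\Lambda_0B$. In a Carnot group $B$ may be any ball, and for compact $M$ we may take $B=M$. Sublevel sets of a maximal function are relatively closed. When we say that $f$ is Lipschitz on one of them, we tacitly discard a null part of the set and modify $f$ on a null set.

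The following lemma goes back to Pansu \cite{Pansu}; for manifolds see \cite{MM,Vod1}. We include a short proof.

\begin{lemma}\label{diff}
Let $f\in\W^{1,p}(\Omega,N)$ be Lipschitz on a measurable set $E$, with $f(E)$ relatively compact. For a.e.\ $x\in E$, the map $\dH f(x)$ extends to a graded homomorphism $Df(x):\G_x\to\G_{f(x)}$. Moreover, as $r\to0$,
\[
\Phi_{f(x),r}^{-1}\circ f\circ\Phi_{x,r}-Df(x)\to0
\]
uniformly on bounded subsets of $\Phi_{x,r}^{-1}(E)$.
\end{lemma}

\begin{proof}
Let $x\in E$ be a density point of $E$. Assume also that it is a Lebesgue point of $|\dH f|\one_{\Omega\setminus E}$ and of the matrix of $\one_E\,\dH f$ in local frames. Put $A=\dH f(x)$. By (S2) and Arzel\`a--Ascoli, any sequence of rescalings subconverges to a Lipschitz map $L:\G_x\to\G_{f(x)}$ fixing the identity.

Let $\xi$ and $\eta$ be the first-layer coordinates of the charts $\Phi_{x,1}$ and $\Phi_{f(x),1}$, cut off so as to be globally smooth. Then $\av_{B(x,r)}|\nh(\eta\circ f-A\xi)|\to0$. By the Poincar\'e inequality, the first-layer component of $L$ is $L^{(1)}(a)=Aa^{(1)}$.

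For $X$ in the first layer, the curve $t\mapsto L(a\exp tX)$ is horizontal, and its first-layer component has constant velocity $AX$. Hence $L(a\exp X)=L(a)\exp(AX)$. The elements $\exp X$ generate $\G_x$, so $L$ is a graded homomorphism extending $A$. It is unique, so the whole family converges.
\end{proof}

By \eqref{hajlasz}, countably many such sets $E$ cover almost all of $\Omega$. Thus $Df$, $J_f$ and $f^\#Y$ are defined a.e. The right side of \eqref{sharp} is an $(n-1)$-form of weight $Q-1$, so $f^\#Y$ is indeed horizontal.

On the $j$-th layer, $Df$ has norm at most $|\dH f|^j$. Hence
\begin{equation}\label{growth}
|J_f|\le|\dH f|^Q,\qquad|f^\#Y|\le C|\dH f|^{Q-1}|Y\circ f|.
\end{equation}
If $e_f\le1/2$, then $\dH f$ is invertible. So $Df$ is surjective, hence invertible, and the same bounds apply to its inverse. Since also $J_f>0$, we get $J_f=1+O(e_f)$ and $(\dH f)^{-1}=(\dH f)^T+O(e_f)$. Combining this with \eqref{growth} for $1/2<e_f\le1$, we find that wherever $e_f\le1$,
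\begin{equation}\label{near}
|J_f-1|\le Ce_f,\qquad|f^\#Y-(\dH f)^T(Y\circ f)|\le Ce_f|Y\circ f|.
\end{equation}

\subsection{$L^p$ estimates for subLaplacians}

We need three classical results on $\L$.

\begin{theorem}\label{RS}
Let $1<p<\infty$ and $\Omega_1\Subset\Omega_2\Subset M$.
\begin{enumerate}
\item[(i)] If $\L w\in\Wl^{k,p}(\Omega_2)$, then $w\in\Wl^{k+2,p}(\Omega_2)$, with the corresponding interior estimate.
\item[(ii)] If $w\in\W^{1,p}(\Omega_2)$ and $\L w=\dv h+h_0$ with $h$ horizontal, then
\[
\norm{w}_{\W^{1,p}(\Omega_1)}\le C\big(\norm{h}_{L^p(\Omega_2)}+\norm{h_0}_{L^p(\Omega_2)}+\norm{w}_{L^p(\Omega_2)}\big).
\]
\item[(iii)] Every point has a neighborhood $U$ such that for each $b\in C_c^\infty(U)$ there is $u\in C^\infty(U)$ with $\L u=b$ and
\[
|\nh u(z)|\le C\int_U d(z,z')^{1-Q}|b(z')|\,d\vol(z'),
\]
where $C$ does not depend on $b$.
\end{enumerate}
\end{theorem}

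Parts (i) and (ii) come from the parametrix $P$ of Rothschild and Stein \cite{RS}. For (ii) one uses that $XPX'$ is an operator of type zero, hence bounded on $L^p$, when $X$ and $X'$ are horizontal. Part (iii) is the gradient bound for a local fundamental solution \cite{NSW,SC}.

\section{Proofs}

\subsection{Proof of Theorem \ref{piola}}

We prove a slightly more general statement, which will also give a degree formula. Keep the hypotheses of Theorem~\ref{piola}, and fix an open set $\Omega''$ with $\Omega'\Subset\Omega''\Subset\Omega$. For $\sigma>0$ put
\[
\delta(x):=\dist(x,E),\qquad\rho(x):=\sigma+\delta(x),\qquad B_x:=B(x,\rho(x)/2).
\]
If $c$ is small, then on $\overline{\Omega''}$ we have
\begin{equation}\label{small}
\lambda\,\delta\le C\big(\lambda^Q\vol(\Omega\setminus E)\big)^{1/Q}\le Cc^{1/Q}.
\end{equation}
So by choosing $c$, and then $\sigma$, we may assume that $\lambda\rho$ is below any fixed threshold depending on $\Omega',\Omega,K$.

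\begin{proposition}\label{approx}
For small $\sigma$ there are a locally Lipschitz map $F_\sigma:\Omega''\to N$ and a compactly supported Lipschitz function $\Psi_\sigma$ on $\Omega''$ with the following properties.
\begin{enumerate}
\item[(i)] If $z\in E$ and $d(x,z)\le\rho(x)$, then $d(F_\sigma(x),f(z))\le C\lambda\rho(x)$. The value $\Psi_\sigma(x)$ is an average of values of $\psi$ on $B_x$.
\item[(ii)] For $Y$ as in Theorem~\ref{piola} and $b\in C_c^\infty(N)$, define $D_\sigma$ and $D$ by
\begin{align*}
D_\sigma\vol&=d\Psi_\sigma\wedge F_\sigma^*(i_Y\vol)+\Psi_\sigma F_\sigma^*(b\vol),\\
D&=\langle f^\#Y,\nh\psi\rangle+\psi\,J_f\,b\circ f.
\end{align*}
Then
\[
\limsup_{\sigma\to0}\Big|\int_{\Omega''}D_\sigma-\int_ED\Big|\le C\int_{\Omega\setminus E}\lambda^{Q-1}\norm{Y}_\infty|\nh\psi|+\lambda^Q\norm{b}_\infty|\psi|.
\]
\end{enumerate}
\end{proposition}

For $b=\dv Y$ we have $D_\sigma\vol=d\big(\Psi_\sigma F_\sigma^*(i_Y\vol)\big)$, which has integral zero. So Theorem~\ref{piola} follows from the proposition.

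\begin{proof}
{\it Step 1: a Whitney covering.} Choose a maximal family of disjoint balls $B(x_j,r_j/100)$, with $x_j\in\overline{\Omega''}$ and $r_j=\rho(x_j)$. The family is finite. Since $\rho$ is $1$-Lipschitz for $d$, the open balls $B(x_j,r_j/20)$ cover $\overline{\Omega''}$. Let $\chi_j$ be a function as in \eqref{cutoff} for $x_j$ and $r_j$.

Call the index $j$ {\it active} at $x$ if $x\in\supp\chi_j$. In that case $|\rho(x)-r_j|\le r_j/10$ and $\supp\chi_j\subset B_x$. By volume comparison, the number of indices active at a point is bounded by a constant independent of $\sigma$, $\lambda$ and $E$.

\smallskip
{\it Step 2: the approximations.} Let $\psi_j$ be the average of $\psi$ on $B(x_j,r_j/20)$, and put $\Psi_\sigma=\sum_j\chi_j\psi_j/\sum_j\chi_j$. This function has compact support in $\Omega''$. The Poincar\'e inequality on $B_x$ and \eqref{cutoff} give, a.e.,
\begin{equation}\label{Psi}
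|\Psi_\sigma(x)|\le C\av_{B_x}|\psi|,\qquad|d\Psi_\sigma(x)|_{\rho(x)}\le C\rho(x)\av_{B_x}|\nh\psi|.
\end{equation}

Pick $z_j\in E$ with $d(x_j,z_j)\le r_j$. Put $y_j=f(z_j)$ and $\Phi_j=\Phi_{y_j,\lambda r_j}$, and define
\[
T_j(y,x):=\Phi_j\big((1-\chi_j(x))\,\Phi_j^{-1}(y)\big).
\]
Thus $T_j(y,x)=y$ if $\chi_j(x)=0$, and $T_j(y,x)=y_j$ if $\chi_j(x)=1$. If $j_1<\dots<j_l$ are the indices active at $x$, let $F_\sigma(x)$ be the point obtained from $y_{j_1}$ by applying $T_{j_1}(\cdot,x),\dots,T_{j_l}(\cdot,x)$ in this order.

The points $y_{j_1},\dots,y_{j_l}$ lie within $C\lambda\rho(x)$ of each other, and $l$ is bounded. By (S1) and induction, all intermediate points lie within $C\lambda\rho(x)$ of $y_{j_1}$, and they have bounded coordinates in the charts involved. Hence $F_\sigma$ is well defined once $\lambda\rho$ is small enough, and (i) holds.

Given $x$, some $\chi_{j_*}$ equals $1$ near $x$, and every index active at a nearby point is active at $x$. So near $x$ the map $F_\sigma$ is obtained from the constant $y_{j_*}$ by applying the $T_j$ with $j>j_*$ active at $x$. By (S1) and \eqref{cutoff}, these have bounded Lipschitz constants when we use $|\cdot|_{\rho(x)}$ on $M$ and $|\cdot|_{\lambda\rho(x)}$ on $N$. Therefore $F_\sigma$ is locally Lipschitz, and a.e.
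\begin{equation}\label{dF}
|dF_\sigma(x)v|_{\lambda\rho(x)}\le C|v|_{\rho(x)}.
\end{equation}

\smallskip
{\it Step 3: the complement of $E$.} In the estimate obtained from \eqref{volr}, \eqref{Psi} and \eqref{dF}, the powers of $\rho$ cancel:
\begin{equation}\label{Dbound}
|D_\sigma(x)|\le C\av_{B_x}\big(\lambda^{Q-1}\norm{Y}_\infty|\nh\psi|+\lambda^Q\norm{b}_\infty|\psi|\big).
\end{equation}
In particular $D_\sigma$ is bounded uniformly in $\sigma$. If $x\notin E$ and $\sigma<\delta(x)/2$, then $B_x\subset B(x,3\delta(x)/4)$. Every $z$ in this last ball lies outside $E$ and has $\delta(z)\asymp\delta(x)$. By the reverse Fatou lemma and Fubini's theorem, $\limsup_{\sigma\to0}\int_{\Omega''\setminus E}|D_\sigma|$ is bounded by the right side of (ii). It remains to prove that
\begin{equation}\label{limitE}
\int_{E\cap\Omega''}D_\sigma\to\int_ED\qquad\text{as }\sigma\to0.
\end{equation}
From now on, constants may depend on $\lambda,\psi,Y$ and $b$.

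\smallskip
{\it Step 4: blow-up at a point of $E$.} Let $x\in E\cap\Omega''$ be a density point of $E$ at which Lemma~\ref{diff} holds. We claim that, for $R\ge1$,
\begin{equation}\label{twoscale}
\limsup_{\sigma\to0}\big|\av_{B(x,R\sigma)}D_\sigma-D(x)\big|\le C/R.
\end{equation}
Consider the rescaled maps
\[
H_\sigma:=\Big(\Phi_{f(x),\sigma}^{-1}\circ F_\sigma\circ\Phi_{x,\sigma},\ \frac{\Psi_\sigma\circ\Phi_{x,\sigma}-\psi(x)}{\sigma}\Big).
\]
Since $x$ is a density point, $\rho\circ\Phi_{x,\sigma}/\sigma\to1$ locally uniformly. By \eqref{Psi}, \eqref{dF} and (S2), any sequence $H_\sigma$ subconverges locally uniformly, with locally bounded Lipschitz constants, to a map
\[
H:\G_x\to\G_{f(x)}\times\R.
\]
This map is $C$-Lipschitz for the left-invariant Riemannian metrics. By (i) and Lemma~\ref{diff}, it stays within distance $C$ of the homomorphism $H_0=(Df(x),\ell)$, where $\ell(a)=\langle\nh\psi(x),a^{(1)}\rangle$.

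On $\G_{f(x)}\times\R$, with $t$ the last coordinate, consider the left-invariant $n$-form
\[
\alpha:=dt\wedge i_{Y(f(x))}\vol+\psi(x)\,b(f(x))\vol .
\]
It is closed, because left-invariant fields on a Carnot group are divergence free. By definition, $H_0^*\alpha=D(x)\vol$. By (S2) and the weak continuity of minors, the functions $D_\sigma\circ\Phi_{x,\sigma}$ converge weakly-$*$ on bounded sets to $H^*\alpha/\vol$ along the subsequence.

Write $H=H_0\exp v$. The map $v$ is bounded, and it is Lipschitz because the adjoint action of a bounded set is bounded. Hence $H_0\exp(\tau v)$, $0\le\tau\le1$, is a Lipschitz homotopy. The homotopy formula gives
\[
H^*\alpha-H_0^*\alpha=d\beta,\qquad|\beta|\le C .
\]
Let $B_R$ be the ball of radius $R$ about the identity of $\G_x$. Test this equation with a function that is $1$-Lipschitz for the Riemannian metric, equals $1$ on $B_R$, and vanishes outside $B_{R+C}$. Since $\vol B_R$ is proportional to $R^Q$, the annulus between the two balls has volume at most $CR^{Q-1}$. So the average of $H^*\alpha/\vol$ on $B_R$ differs from $D(x)$ by at most $C/R$. This proves \eqref{twoscale}.

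\smallskip
{\it Step 5: conclusion.} Fix $R$, and consider the symmetric operator
\[
A_\sigma g(x):=(R\sigma)^{-Q}\int_{B(x,R\sigma)}g .
\]
Take $g=\one_{E\cap\Omega''}/\theta$. By the Lebesgue differentiation theorem, $A_\sigma g\to\one_{E\cap\Omega''}$ boundedly and a.e. Therefore
\[
\int_{E\cap\Omega''}D_\sigma=\int D_\sigma\,A_\sigma g+o(1)=\int_{E\cap\Omega''}\frac{A_\sigma D_\sigma}{\theta}+o(1).
\]
By \eqref{twoscale} and the reverse Fatou lemma, the last integral differs from $\int_ED$ by at most $C/R+o(1)$. As $R$ is arbitrary, \eqref{limitE} follows.
\end{proof}

\begin{corollary}\label{exact}
Let $f\in\Wl^{1,Q}(M,N)$ be continuous. Every point is the center of a ball $B$ in which the following hold.
\begin{enumerate}
\item[(i)] For all $\psi\in C_c^\infty(B)$ and all smooth horizontal fields $Y$ defined near $f(\overline B)$,
\[
\int_B\langle f^\#Y,\nh\psi\rangle+\psi\,J_f\,(\dv Y)\circ f=0 .
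\]
\item[(ii)] Let $U\Subset B$ be open, let $y\notin f(\partial U)$, and let $b\in C_c^\infty(N)$ be supported in the component of $N\setminus f(\partial U)$ containing $y$. Then
\[
\int_UJ_f\,b\circ f=\deg(f,U,y)\int_Nb .
\]
\end{enumerate}
\end{corollary}

\begin{proof}
Take $B$ so small that \eqref{hajlasz} holds on $\Omega=2B$. The map $f$ is $\lambda$-Lipschitz on $E_\lambda=\{\Max|\dH f|\le\lambda/(2C)\}\cap\Omega$. Since $\Max|\dH f|\in L^Q$, we have $\lambda^Q\vol(\Omega\setminus E_\lambda)\to0$ as $\lambda\to\infty$. So (i) follows from Theorem~\ref{piola}, \eqref{growth} and dominated convergence.

For (ii), choose $\psi\in C_c^\infty(U)$ equal to $1$ near the compact set $\overline U\cap f^{-1}(\supp b)$. Apply Proposition~\ref{approx} with $Y=0$ and $E=E_\lambda$. By \eqref{small} and part (i) of the proposition, $F_\sigma$ is uniformly close to $f$ on $\overline U$ when $\lambda$ is large and $\sigma$ is small. Then
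\[
\int D_\sigma=\int_UF_\sigma^*(b\vol)=\deg(f,U,y)\int_Nb .
\]
Let $\sigma\to0$ and then $\lambda\to\infty$.
\end{proof}

\subsection{Proof of Theorem \ref{laplace}}

Apply Theorem~\ref{piola} with $Y=\nh u$. On $E$ use \eqref{near}. On $\Omega\setminus E$ use $|\nh(u\circ f)|\le C(1+e_f)$. For $\psi\in C_c^\infty(\Omega')$ we obtain
\[
\Big|\int\langle\nh(u\circ f),\nh\psi\rangle+\psi\,(\L u)\circ f\Big|\le C\int(e_f+\one_{\Omega\setminus E})(|\nh\psi|+|\psi|).
\]
H\"older's inequality and the Hahn--Banach theorem give $h$ and $h_0$. \qed

\subsection{Compactness and linearization}

Fix an open set $\Omega\Subset M$, a compact set $K\subset N$, a number $\lambda\ge1$ and an exponent $1<p<\infty$. Let $\iota\in C_c^\infty(N,\R^m)$ restrict to an embedding of a neighborhood $N_0$ of $K$, with $\iota(N\setminus N_0)$ at positive distance from $\iota(K)$. Then every $\Theta\in C_c^\infty(N)$ equals $\tilde\Theta\circ\iota$ near $K$ for some smooth $\tilde\Theta$, and
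\begin{equation}\label{chord}
|\Theta(y)-\Theta(y')|\le C|\iota(y)-\iota(y')|\qquad(y\in N,\ y'\in K).
\end{equation}
We use this for the components of $\Theta:=\L\iota$ and for $\Gamma^{ab}:=\langle\nh\iota^a,\nh\iota^b\rangle$. By the chain rule, $u=\iota\circ f$ satisfies
\begin{equation}\label{cometric}
|\langle\nh u^a,\nh u^b\rangle-\Gamma^{ab}\circ f|\le C(e_f+e_f^2).
\end{equation}

Call a sequence $f_k\in\W^{1,p}(\Omega,N)$ {\it admissible} if there are relatively closed sets $E_k\subset\Omega$ such that $f_k$ is $\lambda$-Lipschitz on $E_k$, $f_k(E_k)\subset K$, $e_{f_k}\le1$ a.e.\ on $E_k$, and
\[
\eps_k:=\norm{e_{f_k}}_{L^p(\Omega)}+\vol(\Omega\setminus E_k)^{1/p}\to0 .
\]
Put $u_k=\iota\circ f_k$. By Theorem~\ref{laplace}, on each $\Omega'\Subset\Omega$ and for large $k$,
\begin{equation}\label{system}
\L u_k=\Theta\circ f_k+\dv h_k+h_{0,k},\qquad\norm{h_k}_{L^p}+\norm{h_{0,k}}_{L^p}\le C\eps_k .
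\end{equation}

\begin{lemma}\label{compact}
An admissible sequence has a subsequence such that $u_k\to\iota\circ\phi$ in $\Wl^{1,p}(\Omega)$, for some $\phi\in\I(\Omega,N)$ with values in $K$.
\end{lemma}

\begin{proof}
By Arzel\`a--Ascoli, a subsequence of $f_k$ converges in measure to a map $\phi:\Omega\to K$ that is $\lambda$-Lipschitz for $d$. So $u_k\to u:=\iota\circ\phi$ and $\Theta\circ f_k\to\Theta\circ\phi$ in $L^p$. Theorem~\ref{RS}(ii), applied to $u_k-u_l$, gives convergence in $\Wl^{1,p}$. In the limit,
\begin{equation}\label{semilinear}
\L u=\tilde\Theta(u).
\end{equation}
We now bootstrap as in \cite{CL}. If $u\in\Wl^{j,q}$ for all $q<\infty$, which is true for $j=1$, then the same holds for $\tilde\Theta(u)$. So $u\in\Wl^{j+2,q}$ for all $q$ by Theorem~\ref{RS}(i). Hence $u$ and $\phi$ are smooth.

Along a further subsequence, $f_k$, $\nh u_k$ and $e_{f_k}$ converge a.e. Then \eqref{cometric} gives $\langle\nh u^a,\nh u^b\rangle=\Gamma^{ab}\circ\phi$. The covectors $d\iota^a$ span $T^*N$ over $K$, so $d\phi$ carries the cometric of $M$ to that of $N$. As the ranks agree, $d\phi$ maps $\Delta_x$ isometrically onto $\Delta_{\phi(x)}$. By bracket generation $d\phi$ is onto, so $\phi$ is a local isometry.

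Finally, $J_f(x)$ depends continuously on $f(x)$ and $\dH f(x)$. So $J_{f_k}\to J_\phi$ a.e., and $J_\phi=1$ by \eqref{near}.
\end{proof}

A {\it Killing field} is a smooth vector field whose local flow consists of local isometries.

\begin{lemma}\label{linear}
Let $f_k$ be admissible. Let $\phi_k\in\I(\Omega,N)$ take values in $K$ and converge to $\phi$ in $C^\infty_{\rm loc}$. Suppose that $0<\delta_k\to0$, that $\eps_k/\delta_k\to0$, and that
\[
w_k:=\frac{\iota\circ f_k-\iota\circ\phi_k}{\delta_k}
\]
is bounded in $\W^{1,p}(\Omega)$. Then a subsequence of $w_k$ converges in $\Wl^{1,p}(\Omega)$ to $V(\iota\circ\phi)$, for some Killing field $V$ on $\Omega$.
\end{lemma}

\begin{proof}
Put $u=\iota\circ\phi$. By Rellich's theorem we may assume that $w_k\to w$ in $L^p_{\rm loc}$ and a.e. Smooth local isometries preserve the Popp volume, so $\L(\iota\circ\phi_k)=\Theta\circ\phi_k$. Subtracting this from \eqref{system} gives
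\[
\L w_k=g_k+\frac{\dv h_k+h_{0,k}}{\delta_k},\qquad g_k:=\frac{\Theta\circ f_k-\Theta\circ\phi_k}{\delta_k}.
\]
By \eqref{chord} we have $|g_k|\le C|w_k|$. Also $g_k\to d\tilde\Theta(u)w$ a.e., and hence in $L^p_{\rm loc}$. Theorem~\ref{RS}(ii), applied to $w_k-w_l$, shows that $w_k\to w$ in $\Wl^{1,p}$. The limit solves the linear system $\L w=d\tilde\Theta(u)w$, so it is smooth by Theorem~\ref{RS}(i).

At a.e.\ point, $w(x)$ is a limit of rescaled chords of $\iota(N_0)$ whose endpoints tend to $u(x)$. So $w(x)$ is tangent to $\iota(N_0)$. Since $\phi$ is a local diffeomorphism, $w=Vu$ for a smooth vector field $V$.

Pass to a subsequence along which $\nh w_k\to\nh w$ and $e_{f_k}/\delta_k\to0$ a.e. From \eqref{cometric} for $f_k$ subtract the exact identity for $\phi_k$, divide by $\delta_k$, and take the pointwise limit. This gives
\[
\langle\nh Vu^a,\nh u^b\rangle+\langle\nh u^a,\nh Vu^b\rangle=V(\Gamma^{ab}\circ\phi)=V\langle\nh u^a,\nh u^b\rangle .
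\]
The covectors $du^a$ span $T^*\Omega$, so the Lie derivative of the cometric along $V$ vanishes. Hence $V$ is a Killing field.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

Take $\Omega=M$ and $K=N$. The elements of $\I:=\I(M,N)$ are $1$-Lipschitz for $d$ and solve \eqref{semilinear}. By the estimates of Theorem~\ref{RS}(i), the set $\I$ is compact in $C^\infty$.

Suppose the theorem fails. Then there are maps $f_k$ with $\delta_k>k\norm{e_{f_k}}_{L^p}$, where
\[
\delta_k:=\min_{\phi\in\I}\norm{\iota\circ f_k-\iota\circ\phi}_{\W^{1,p}},
\]
and $\delta_k:=1$ if $\I=\emptyset$. Since $|\dH f|\le1+e_f$, we have $\delta_k\le C(1+\norm{e_{f_k}}_{L^p})$. Thus $\norm{e_{f_k}}_{L^p}\to0$.

Put $E_k=\{\Max e_{f_k}\le1\}$. By \eqref{hajlasz} and the maximal theorem, the sequence is admissible with a fixed $\lambda$, and $\eps_k\le C\norm{e_{f_k}}_{L^p}=o(\delta_k)$. By Lemma~\ref{compact}, $\I\neq\emptyset$ and $\delta_k\to0$ along a subsequence.

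Let $\phi_k\in\I$ attain the minimum, and assume that $\phi_k\to\phi$ in $C^\infty$. By Lemma~\ref{linear}, along a subsequence $w_k\to V(\iota\circ\phi)$ in $\W^{1,p}(M)$, for a Killing field $V$ on $M$. The maps $\phi_k':=\phi_k\circ\exp(\delta_kV)$ belong to $\I$, and
\[
\frac{\iota\circ\phi_k'-\iota\circ\phi_k}{\delta_k}\to V(\iota\circ\phi)\qquad\text{in }C^1 .
\]
Hence $\norm{\iota\circ f_k-\iota\circ\phi'_k}_{\W^{1,p}}=o(\delta_k)$, which contradicts the definition of $\delta_k$. \qed

\subsection{Proof of Theorem \ref{carnot}}

Write $y=(y^{(1)},\dots,y^{(s)})$ for exponential coordinates on $\G$. Given a compact set $K\subset\G$, we use $\iota=(\chi y,\chi)$, where $\chi\in C_c^\infty(\G,[0,1])$ equals $1$ near $K$. Let $\Rot$ be the compact group of orientation-preserving isometric automorphisms. We identify its elements with their restrictions to the first layer.

By \cite[Theorem 1.1]{LO}, an isometry between connected open subsets of $\G$ is the restriction of an automorphism followed by a left translation. So on a ball $B$, every $\phi\in\I(B,\G)$ has constant horizontal differential, which lies in $\Rot$. Differentiating along a flow, we see that if $V$ is a Killing field on $B$, then the horizontal differential of $Vy^{(1)}$ is a constant element of the Lie algebra of $\Rot$.

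\begin{lemma}\label{layers}
Let $B$ be a ball centered at the identity. Let $f\in\W^{1,p}(B,\G)$ be $\lambda$-Lipschitz on a set $E$ with $\vol E\ge\frac12\vol B$. There is a compact set $K\supset B$, depending only on $B$ and $\lambda$, such that after composing $f$ with a left translation we have $f(E)\subset K$ and
\[
\norm{\iota\circ f-\iota}_{\W^{1,p}(B)}\le C\big(\norm{\dH f-\id}_{L^p(B)}+\vol(B\setminus E)^{1/p}\big).
\]
\end{lemma}

\begin{proof}
First translate so that $f(E)$ contains the identity. The component $(gy)^{(j)}$ equals $g^{(j)}+y^{(j)}$ plus a polynomial in the lower layers of $g$ and $y$. So we can choose $g^{(1)},\dots,g^{(s)}$ successively, with $g$ bounded, in such a way that after translating by $g$ each $f^{(j)}-y^{(j)}$ has mean zero on $E$. This determines $K$.

The horizontal gradient of $y^{(j)}$ is a polynomial in the lower layers. Hence, a.e.\ on $E$,
\[
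|\nh(f^{(j)}-y^{(j)})|\le C|\dH f-\id|+C\sum_{i<j}|f^{(i)}-y^{(i)}|.
\]
On $B\setminus E$, the function $\iota\circ f-\iota$ and its horizontal gradient are bounded by $C(1+|\dH f-\id|)$. The last component of $\iota\circ f-\iota$ vanishes on $E$, and so does its gradient a.e. Now apply the Poincar\'e inequality to the other components, by induction on $j$.
\end{proof}

For an open set $U$, define the {\it excess}
\[
\mathcal X_f(U):=\min_{R\in\Rot}\norm{\dH f-R}_{L^p(U)},
\]
and put $\Lambda=3\Lambda_0$.

\begin{lemma}\label{excess}
For every $\tau>0$ there is $C_\tau$ such that, for all balls $B$ and all $f\in\W^{1,p}(\Lambda B,\G)$,
\[
\mathcal X_f(B)\le\tau\,\mathcal X_f(\Lambda B)+C_\tau\norm{e_f}_{L^p(\Lambda B)}.
\]
\end{lemma}

\begin{proof}
By translation and dilation we may take $B$ to be the unit ball. Suppose there are maps $f_k$ with
\begin{equation}\label{contra}
\mathcal X_{f_k}(B)>\tau\delta_k+k\norm{e_{f_k}}_{L^p(\Lambda B)},\qquad\delta_k:=\mathcal X_{f_k}(\Lambda B).
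\end{equation}
As before, $\norm{e_{f_k}}_{L^p(\Lambda B)}\to0$. Composing with elements of $\Rot$, we may assume that $\delta_k=\norm{\dH f_k-\id}_{L^p(\Lambda B)}$.

Put $\Omega=3B$ and $E_k=\{\Max e_{f_k}\le1\}\cap\Omega$, and translate $f_k$ as in Lemma~\ref{layers}. The sequence is then admissible. Since $\delta_k\ge\mathcal X_{f_k}(B)$, inequality \eqref{contra} gives $\eps_k=o(\delta_k)$ and
\[
\norm{\iota\circ f_k-\iota}_{\W^{1,p}(\Omega)}\le C\delta_k .
\]

On $E_k$, the map $\dH f_k$ is the horizontal differential of the first-layer block of $\iota\circ f_k$. On $\Omega\setminus E_k$, its $L^p$ norm is $O(\eps_k)$. So Lemma~\ref{compact} gives $\mathcal X_{f_k}(B)\to0$ along a subsequence, and then $\delta_k\to0$ by \eqref{contra}.

We may now apply Lemma~\ref{linear} with $\phi_k=\id$. Along a subsequence, $(\dH f_k-\id)/\delta_k$ converges in $L^p(B)$ to a constant element $a$ of the Lie algebra of $\Rot$. Therefore
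\[
\mathcal X_{f_k}(B)\le\norm{\dH f_k-\exp(\delta_ka)}_{L^p(B)}=o(\delta_k),
\]
which contradicts \eqref{contra}.
\end{proof}

To finish, we use the chain property of John domains \cite{BKL,FLW}. The domain $\Omega$ is covered by balls $B_0,B_1,\dots$ such that $\sum_j\one_{\Lambda B_j}\le C_0\one_\Omega$ and
\[
\int_\Omega|g-c_0|^p\le C_0\sum_j\int_{B_j}|g-c_j|^p
\]
for all $g\in L^p(\Omega)$ and all constants $c_j$. Here $C_0$ depends only on $\G$, $p$ and the John constant.

Take $g=\dH f$, and let $c_j\in\Rot$ realize $\mathcal X_f(B_j)$. Testing each $\mathcal X_f(\Lambda B_j)$ with the minimizer for $\Omega$ gives $\sum_j\mathcal X_f(\Lambda B_j)^p\le C_0\mathcal X_f(\Omega)^p$. Hence Lemma~\ref{excess} yields
\[
\mathcal X_f(\Omega)^p\le C\tau^p\mathcal X_f(\Omega)^p+CC_\tau^p\norm{e_f}^p_{L^p(\Omega)},
\]
with $C$ independent of $\tau$. Choose $\tau$ so that $C\tau^p\le1/2$. \qed

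\subsection{Proof of Corollary \ref{john}}

By Lemma~\ref{diff}, the singular values of $\dH f$ lie in $[(1+\eps)^{-1},1+\eps]$, so $J_f\ne0$ a.e. Since $f$ is an orientation-preserving homeomorphism onto its image, Corollary~\ref{exact}(ii) gives $J_f\ge0$ a.e. Thus $e_f\le\eps$.

Take $p>Q$. Part (i) follows from Theorem~\ref{main}, Morrey's inequality, and the bound $d(y,y')\le C|\iota(y)-\iota(y')|^{1/s}$, which is a consequence of (S1). For (ii), normalize $B$ to be the unit ball and compose $f$ with the inverse of the automorphism given by Theorem~\ref{carnot}. Then apply Lemma~\ref{layers} with $E=B$, followed by the same two inequalities.

For optimality, let $f$ be the dilation by $1+\eps$, and fix $Z\neq0$ in the top layer with $\exp Z\in B$. Suppose that an isometry $\phi(y)=gR(y)$ satisfies $d(f,\phi)\le\eta$ on $B$. Evaluate at the identity $o$ and at $\exp Z$. Since the top layer is central,
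\[
d\big(o,\exp((1+\eps)^sZ-RZ)\big)\le2\eta .
\]
As $|RZ|=|Z|$, this forces $\eta\ge c\,\eps^{1/s}$. \qed

\subsection{Proof of Theorem \ref{resh}}

{\it Step 1: an integral estimate near a fiber.} Fix $x_0\in M$, and put $y=f(x_0)$ and $t(z)=d(z,y)$. Choose $k_0\ge2$ so that $B(y,2^{1-k_0})$ lies in a neighborhood of $y$ as in Theorem~\ref{RS}(iii). Let $B$ be a ball about $x_0$ as in Corollary~\ref{exact}, with $f(\overline B)\subset B(y,2^{-k_0})$.

Let $0\le\chi_k\le1$ be smooth, equal to $1$ on $B(y,2^{-k})$ and supported in $B(y,2^{1-k})$. For $l\ge k_0$ put
\[
b_l:=\sum_{k=k_0}^lk^{-Q}2^{kQ}\chi_k .
\]
Solve $\L u_l=b_l$ by Theorem~\ref{RS}(iii), and let $Y_l=\nh u_l$.

Fix $z\in B(y,2^{-k_0})$, and let $j$ be the largest integer $j\le l$ with $t(z)<2^{-j}$. Then $b_l(z)\ge j^{-Q}2^{jQ}$. Since balls of radius $r$ have volume comparable to $r^Q$,
\begin{align*}
|Y_l(z)|&\le C\sum_{k=k_0}^lk^{-Q}\max\{t(z),2^{-k}\}^{1-Q}\\
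&\le C\sum_{k_0\le k\le j}k^{-Q}2^{k(Q-1)}+C\,2^{j(Q-1)}\sum_{k>j}k^{-Q}\le Cj^{1-Q}2^{j(Q-1)} .
\end{align*}
Thus $|Y_l|\le Cb_l^{(Q-1)/Q}$ on $f(B)$, with $C$ independent of $l$.

Apply Corollary~\ref{exact}(i) to $Y_l$ and $\psi^Q$, where $0\le\psi\in C_c^\infty(B)$. By \eqref{growth} and the distortion inequality,
\[
\int\psi^QJ_f\,b_l\circ f\le C\int\psi^{Q-1}|\nh\psi|\,\big(K_fJ_f\,b_l\circ f\big)^{(Q-1)/Q}.
\]
H\"older's inequality then bounds the left side by $C\int K_f^{Q-1}|\nh\psi|^Q$. Letting $l\to\infty$, we conclude that $\omega^QJ_f\in L^1_{\rm loc}(B)$, where
\[
\omega:=\frac1{(t\circ f)\log(1/t\circ f)}\ \text{ on }\{f\ne y\},\qquad\omega:=0\ \text{ on }\{f=y\}.
\]
Put $q=Q\gamma/(\gamma+1)$, so that $Q-1<q<Q$. Since $\omega|\dH f|\le K_f^{1/Q}(\omega^QJ_f)^{1/Q}$, H\"older's inequality gives
\begin{equation}\label{loglog}
\omega\,|\dH f|\in L^q_{\rm loc}(B).
\end{equation}

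\smallskip
{\it Step 2: fibers are totally disconnected.} Suppose that $Z=f^{-1}(y)$ contains a nondegenerate continuum. If $Z$ has interior, let $x_0$ be a boundary point of that interior; one exists because $M$ is connected and $Z\ne M$. Otherwise let $x_0$ be a point of the continuum. In both cases, every neighborhood of $x_0$ contains nondegenerate continua $C_1\subset Z$ and $C_2\subset M\setminus Z$. Choose them in a ball about $x_0$ much smaller than the ball $B$ of Step~1.

For $T>0$, the continuous function
\[
v_T:=\min\{T,\log\log(1/t\circ f)\}
\]
has $\omega|\dH f|$ as a weak upper gradient. It equals $T$ on $C_1$, and on $C_2$ it is bounded above by a constant $T_0$ independent of $T$. Since $q>Q-1$, the pair $(C_1,C_2)$ has positive $q$-capacity in $\frac12B$, by the Poincar\'e inequality and the volume bounds \cite[Theorem 5.9]{HeK}. Hence
\[
\int_{\frac12B}(\omega|\dH f|)^q\ge c\,(T-T_0)^q\qquad\text{for all }T>T_0,
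\]
which contradicts \eqref{loglog}. So the fibers of $f$ are closed sets with no nondegenerate subcontinuum, and therefore they are zero-dimensional.

\smallskip
{\it Step 3: the degree.} We conclude with the argument of Titus and Young \cite{TY}. Let $U$ be as in Corollary~\ref{exact}(ii), and let $y\in f(U)\setminus f(\partial U)$. Choose $b\ge0$ as in that corollary, with $b(y)>0$. If $\int_UJ_f\,b\circ f=0$, then $J_f$, and so $\dH f$, vanishes a.e.\ on a nonempty open set. There $f$ is locally constant, contrary to Step~2. Hence
\begin{equation}\label{degree}
\deg(f,U,y)\ge1\qquad\text{for all }y\in f(U)\setminus f(\partial U).
\end{equation}

By Step~2, every $x\in M$ has arbitrarily small open neighborhoods $U$ with $y:=f(x)\notin f(\partial U)$. By \eqref{degree}, $f(U)$ contains the component of $N\setminus f(\partial U)$ through $y$. So $f$ is open.

Suppose that $U$ contains $k$ distinct points of $f^{-1}(y)$. The compact zero-dimensional set $U\cap f^{-1}(y)$ can be covered by $k$ disjoint open subsets $U_i$ of $U$, each of which meets it, with $y\notin f(\partial U_i)$. By additivity of the degree and \eqref{degree},
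\[
k\le\sum_i\deg(f,U_i,y)=\deg(f,U,y).
\]
So $U\cap f^{-1}(y)$ is finite, and $f$ is discrete. \qed

\end{document}
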